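\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{titlesec}
\titleformat{\subsubsection}[runin]{\normalfont}{\thesubsubsection}{0pt}{}[.]
\newcommand{\block}{\par\subsubsection{}}
\newcommand{\Stat}[2]{\par\medskip\textbf{#1 : }{\itshape #2}\par\medskip}
\newcommand{\Th}[1]{\Stat{Theorem}{#1}}
\newcommand{\Prop}[1]{\Stat{Proposition}{#1}}
\newcommand{\Lem}[1]{\Stat{Lemma}{#1}}
\newcommand{\Cor}[1]{\Stat{Corollary}{#1}}
\newcommand{\Def}[1]{\Stat{Definition}{#1}}
\newcommand{\Dem}[1]{\par\smallskip\textbf{Proof : }\par #1 $\square$\par\bigskip}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\la}{\mathsf{a}}
\newcommand{\lb}{\mathsf{b}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\cl}[1]{\langle #1\rangle}
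\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title{Strict $\infty$-groupoids with weak units\\ see exactly two stable stems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the $\infty$-groupoids of S.~Henry's general form of C.~Simpson's semi-strictification conjecture: all compositions and whiskerings are strictly associative and satisfy the exchange law, while units and inverses are weak. We determine, up to retracts, the $3$-connected homotopy types that they model. These are the infinite loop spaces of modules over the truncated sphere spectrum $\tau_{\leqslant 2}\mathbb{S}$.

In particular this form of the conjecture is false. For $n\geqslant 4$, the $m$-type of $S^n$ has such a model if and only if $m\leqslant n+2$. A $3$-connected space in which $2$ is inverted has one if and only if it is a product of Eilenberg--MacLane spaces.
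\end{abstract}

\tableofcontents

\section*{Introduction}

Strict $\infty$-groupoids model few homotopy types: in the simply connected case, only the products of Eilenberg--MacLane spaces \cite{Ara}. M.~Kapranov and V.~Voevodsky claimed in \cite{KV} that weakening the inverses is enough to obtain all homotopy types. C.~Simpson refuted this in \cite{Simpson}, and conjectured that it becomes true when the units are weakened as well. A.~Joyal and J.~Kock confirmed a version of this for simply connected $3$-types \cite{JK}.

In \cite{H1}, S.~Henry proved that positive polygraphs form a presheaf category, and used this to give the conjecture a precise form in terms of non-unital $\infty$-categories. In \cite{H2} he proved a ``regular'' variant, where only diagrams shaped like balls can be composed, and left open the ``general'' conjecture, where all compositions are available. The semi-strictification theorem of C.~Chanavat and A.~Hadzihasanovic \cite{CH} also concerns compositions of the regular kind.

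\bigskip

We call the $\infty$-groupoids of the general conjecture \emph{Simpson groupoids}, and we say that a space is \emph{modelled} if it is the homotopy type of one of them. Let $R=\tau_{\leqslant 2}\mathbb{S}$ be the second Postnikov truncation of the sphere spectrum. It is a ring spectrum with homotopy groups $\Z$, $\Z/2$, $\Z/2$, generated by $1$, $\eta$, $\eta^2$. Our main result (\ref{ThObstruction} and \ref{ThModels}) is the following.

\Th{For every $R$-module $M$, the space $\Omega^\infty M$ is modelled. Conversely, the $3$-connected cover of any modelled space is a retract of $\Omega^\infty M$ for some $R$-module $M$.}

So, among $3$-connected types, passing from strict units to weak units replaces the ring $\Z=\tau_{\leqslant 0}\mathbb{S}$ by $\tau_{\leqslant 2}\mathbb{S}$. The consequences announced in the abstract, which do not involve retracts, are derived in \ref{CorFinal}. It also follows that the geometric realization functor conjectured in \cite[A.9]{H1} does not exist. We do not classify the types which are not $3$-connected, and we do not know whether the word ``retract'' can be removed at the prime $2$.

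\bigskip

Several ingredients come from earlier work. Placing cells on separate strands to imitate the Eckmann--Hilton argument without units is the idea of \cite{JK}, whose ``train track'' construction is also the ancestor of our models. The spectra we use are those of G.~Segal's partial abelian monoids \cite{Segal73,Segal74}, with sums indexed by disjoint supports as in \cite{Schwede}. Proposition \ref{PropHurwitz} is a version, for pure braids, of the Conway--Parker theorem on Hurwitz orbits (see \cite{FV}, and \cite{Fried} for $3$-cycles). It is also close to the description of universal central extensions in \cite{BL}. We give a direct proof of the form we need.

Section \ref{SecPrelim} fixes the definitions. The ideas behind the two halves of the theorem are explained at the beginning of sections \ref{SecObstruction} and \ref{SecModels}.

\section{Preliminaries}\label{SecPrelim}

\subsection{Simpson groupoids}

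\block An $\infty$-category is always strict; we say ``$(\infty,1)$-category'' for the homotopical notion. We use the conventions of \cite{H1}. There is a single set of arrows, the $k$-source and $k$-target are $\pi_k^-$ and $\pi_k^+$, the compositions $\#_k$ are written in diagrammatic order, and an arrow is identified with its identities. A $k$-arrow is thus an arrow of dimension at most $k$. For parallel $k$-arrows $s,t$, the arrows with $k$-source $s$ and $k$-target $t$ form an $\infty$-category $\Hom_k(s,t)$, whose objects are $(k+1)$-arrows.

An $\infty$-category $X$ is \emph{non-unital} \cite[A.5]{H1} if $\pi_k^\pm x$ has dimension $k$ whenever $x$ has dimension greater than $k$, and if the dimension of a composite is the maximum of the dimensions of its factors. Morphisms are required to preserve dimension. If $s,t$ are parallel of dimension $k$, we write $X(s,t)$ for the part of $\Hom_k(s,t)$ made of arrows of dimension greater than $k$. It is again non-unital, and $\Hom_k(s,t)$ differs from it only by an isolated object when $s=t$.

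\block\label{DefSimpson} For $s,t$ of dimension $k$, a \emph{whiskering} is a functor $X(s,t)\to X(s',t')$ obtained by composing repeatedly, on either side and along various $\#_j$ with $j\leqslant k$, with fixed $(k+1)$-arrows. The identity of $X$ also counts as a whiskering. A \emph{division problem} consists of a whiskering $F$, an object $v$ of its target, and a direction. A solution is an object $z$ of its source together with an arrow $Fz\to v$, or $v\to Fz$, according to the direction. This arrow must have dimension exactly one more than $v$.

\Def{A \emph{Simpson groupoid} is a non-unital $\infty$-category in which every division problem has a solution.}

If $X$ is a Simpson groupoid, so is each $X(s,t)$. Every object $v$ receives an arrow $f:z\to v$. Dividing $f$ by $f$ shows that $X(v,v)$ is non-empty, and dividing again shows that $X(v,z)$ is non-empty. Being joined by an arrow is therefore an equivalence relation on objects, with quotient denoted $\pi_0X$.

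A morphism is an \emph{equivalence} if it is surjective on $\pi_0X$ and on all the $\pi_0X(s,t)$. It is then bijective on these sets. Whiskerings induce whiskerings on all the $X(s,t)$, so they are equivalences. In particular $\pi_0X(s,s)$ is a group.

\block\label{HenryMS} A \emph{horn} is the sub-polygraph of a positive plex obtained by deleting the top cell and one cell of codimension one. We use the following results of Henry (\cite[section 5]{H2}, summarized in \cite[A.7]{H1}).

Non-unital $\infty$-categories form a combinatorial weak model category \cite{H3}, with generating cofibrations the $\partial D_k\to D_k$. Its cofibrant objects are the free ones on positive polygraphs. Fibrant objects, and fibrations between them, are defined by the lifting property against horn inclusions. Weak equivalences between fibrant objects are detected by homotopy groups. The Gray product of a positive polygraph with $D_1$ is a cylinder object. This structure is Quillen equivalent to one on positive polygraphs.

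A map out of a horn is a division problem, and every division problem arises in this way from the plex representing its boundary. So the fibrant objects are the Simpson groupoids, and the fibrations between them are the morphisms along which solutions of division problems lift.

We write $\Gcal$ for the associated $(\infty,1)$-category. It is presentable, because every combinatorial weak model category is connected by Quillen equivalences to a combinatorial model category \cite[theorem 35]{BH}. The homotopy type of a Simpson groupoid $X$ is $\Map_\Gcal(D_0,X)$. The general Simpson conjecture predicts that $\Gcal$ is equivalent to the $(\infty,1)$-category of spaces by this functor.

\subsection{Classifying spaces}

\block For an $\infty$-category $C$, let $|C|$ be the union over $n$ of the diagonals of the $n$-fold nerves of its underlying $n$-categories. This functor preserves finite products, and $|C|$ is the classifying space of the simplicial category with hom-spaces $|\Hom_0(x,y)|$.

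\block\label{LemIdeal}
\Lem{Let $C$ be a simplicial category, and let $I(x,y)\subset C(x,y)$ be unions of components, stable under composition with $C$ on both sides. Suppose that each $I(x,x)$ is non-empty, and that composition on either side with any vertex of $C$ is a weak equivalence on the spaces $I(x,y)$. Then $I(x,y)$ is naturally equivalent to the space of paths from $x$ to $y$ in $BC$.}

\Dem{Choose a vertex $f\in I(x,x)$. Let $F$ be the sequential colimit of the functor $C(x,-)$ along composition with $f$. It is also the colimit of $I(x,-)$, so $I(x,-)\to F$ is an equivalence. Since $F$ is a filtered colimit of representable functors, $\hocolim_C F$ is contractible. Since $F$ inverts all arrows, $F(y)$ is the homotopy fibre of $\hocolim_C F\to BC$ at $y$, by Quillen's theorem B.}

\block\label{PropLoops}
\Prop{If $X$ is a Simpson groupoid, then $\pi_0|X|=\pi_0X$, and $|X(x,y)|$ is naturally equivalent to the space of paths from $x$ to $y$ in $|X|$. Equivalences of Simpson groupoids, and in particular whiskerings, induce weak equivalences of classifying spaces.}

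\Dem{The claim on $\pi_0$ is clear. Assume by induction that all equivalences of Simpson groupoids induce equivalences of $r$-types. Then lemma \ref{LemIdeal} applies to the category with hom-spaces $\tau_{\leqslant r}|\Hom_0(x,y)|$ and to the subspaces $\tau_{\leqslant r}|X(x,y)|$. Its classifying space has the same $(r+1)$-type as $|X|$. So the map from $|X(x,y)|$ to the path space is an equivalence of $r$-types, and it follows that equivalences induce equivalences of $(r+1)$-types.}

\block\label{Frames} We will need to let an arrow vary in a family. Let $X$ be a cofibrant Simpson groupoid. Starting from $X_0=X$, factor each map from the latching object to the matching object as an acyclic cofibration followed by a fibration. This gives a simplicial object $X_\bullet$, called a \emph{frame} of $X$. As in \cite[chapter 5]{Hovey}, the maps $X_q\to X^{\partial\Delta^q}$ are fibrations, the maps $X_q\to X^{\Lambda^q_i}$ are acyclic fibrations, and $X_\bullet$ computes mapping spaces into $X$.

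We regard the arrows of $X$ as arrows of every $X_q$, and write $O(s,t)$ for the simplicial set of objects of $X_\bullet(s,t)$.

\Lem{The maps $O(s,t)\to|X_\bullet(s,t)|\leftarrow|X(s,t)|$ are weak equivalences. The same holds with $X$ in place of $X(s,t)$, so that $|X|\simeq\Map_\Gcal(D_0,X)$.}

\Dem{The second map is a degreewise weak equivalence by \ref{PropLoops}. For the first, fix a vertex $z$ of $O(s,t)$, and let $P$ be the simplicial set of one-dimensional arrows of $X_\bullet(s,t)$ with source $z$. The two lifting properties of a frame say that $P$ is contractible and that the target map $P\to O(s,t)$ is a Kan fibration. Its fibre at $z$ is $O(z,z)$.

In particular two vertices joined by an arrow lie in the same component of $O(s,t)$, so our map is bijective on $\pi_0$. The fibration maps to the path fibration of $|X_\bullet(s,t)|$. By \ref{PropLoops}, this identifies the effect of our map on $\pi_r$ at $z$ with the effect of $O(z,z)\to|X_\bullet(z,z)|$ on $\pi_{r-1}$. We conclude by induction on $r$.}

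\subsection{Nets and their spectra}

\block
\Def{A \emph{net} $Z$ on a countably infinite set $I$ consists of non-empty simplicial sets $Z_S$, for $S\subset I$ finite, with $Z_\emptyset$ a point, and of unital, associative and commutative products $Z_S\times Z_{S'}\to Z_{S\cup S'}$ for disjoint $S,S'$.}

A net is a partial abelian monoid. It has a $\Gamma$-space, whose value on a pointed set with $k$ other elements is $\coprod Z_{S_1}\times\dots\times Z_{S_k}$, the sum being over the tuples of pairwise disjoint sets. Let $K^+(Z)$ be the associated connective spectrum. If $*$ is the terminal net, we put
\[K(Z)=\text{fibre of }K^+(Z)\to K^+(*).\]
A choice of \emph{base points}, one vertex in each $Z_{\{i\}}$, splits this map and identifies $K(Z)$ with the cofibre of $K^+(*)\to K^+(Z)$.

A map to a net $Z'$ on another set $I'$ is given by pairwise disjoint finite sets $U(i)\subset I'$ and multiplicative maps $Z_S\to Z'_{U(S)}$, where $U(S)=\bigcup_{i\in S}U(i)$. It induces a map $K(Z)\to K(Z')$. A \emph{pairing} is given in the same way by pairwise disjoint sets $U(i,i')$ and maps $Z_S\times Z'_{S'}\to Z''_{U(S\times S')}$, multiplicative in each variable. It induces a pairing of $\Gamma$-spaces and hence, after projection, a map $K(Z)\otimes K(Z')\to K(Z'')$.

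\block\label{Sums} Put $(Z\boxtimes Z')_S=\coprod_{S=S_1\sqcup S_2}Z_{S_1}\times Z'_{S_2}$. The quotient of its $\Gamma$-space by the wedge of those of $Z$ and $Z'$ is the diagonal of a functor of two pointed sets, reduced in each. It is therefore $(2n-1)$-connected on $S^n$, and
\[K^+(Z\boxtimes Z')\simeq K^+(Z)\oplus K^+(Z').\]
This has two consequences. First, the pointwise product of two maps of nets with disjoint supports induces the sum of the two maps of spectra. Second, when base points are chosen, the bar construction $[r]\mapsto Z\boxtimes *^{\boxtimes r}$ has spectrum $K(Z)$. Explicitly, $K(Z)$ is the spectrum of the $\Gamma$-space
\[Z^h(k)=\hocolim_{S_1,\dots,S_k\text{ disjoint}}Z_{S_1}\times\dots\times Z_{S_k},\]
where the transition maps multiply by base points.

\block\label{LemNet} For $S$ infinite, let $Z_S$ be the colimit over the finite subsets of $S$. We write $Z_S^+$ for its plus construction. We call $Z$ \emph{invertible} if multiplication by any vertex of $Z_{S'}$ is a weak equivalence $Z_S\to Z_{S\cup S'}$, for all disjoint finite $S,S'$ with $S\neq\emptyset$.

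\Lem{Suppose that $Z_S^+\to Z_{S'}^+$ is a weak equivalence for all infinite $S\subset S'$, and that the monoid $\pi_0Z_I$ is a group. Then $\Omega^\infty K(Z)\simeq Z_I^+$, naturally in $Z$. If $Z$ is invertible, then $\Omega^\infty K(Z)\simeq Z_S$ for every non-empty $S$.}

\Dem{Identify $I$ with $\N$. Let $\mathcal P$ be the poset of $k$-tuples of pairwise disjoint infinite sets of density zero. For a tuple $S$ of disjoint finite sets, the poset of the $U\in\mathcal P$ containing $S$ is contractible. Indeed, given finitely many such $U$, there is a $V\in\mathcal P$ disjoint from all of them, and then $U\subset U\cup V\supset S\cup V$.

So $\mathcal P$ is contractible and $Z^h(k)\simeq\hocolim_{U\in\mathcal P}\prod Z_{U_j}$. The plus construction is a localization of spaces preserving finite products, hence $Z^h(k)^+\simeq(Z_I^+)^k$. It does not change the spectrum of a $\Gamma$-space, as it preserves homology. Segal's theorem gives the first claim. The second is proved in the same way, with no plus construction.}

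\section{The action of the truncated sphere}\label{SecObstruction}

In this section $X$ is a Simpson groupoid, which we may assume cofibrant and connected. We show that its $3$-connected cover is a retract of the infinite loop space of an $R$-module.

The Eckmann--Hilton argument fails in $X$ because a cell cannot have an identity as its source or target. But a cell can be given an extra strand of its own, on which no other cell acts. From dimension $4$ on, such ``private'' strands do not obstruct one another, and cells equipped with them commute as they would in a unital category. The price is that each such cell can be used only once. This gives a net, whose spectrum $E$ deloops the $3$-connected cover (\ref{PropDeloop}).

An arbitrary $4$-arrow $x$, on the other hand, can be used many times. We close off many copies of $x$ by private caps, and construct $5$-arrows which permute three copies by cutting and splicing their strands. The central observation is that these $5$-arrows satisfy the Hurwitz relations for branched covers \emph{strictly}, and that the same holds for $6$-arrows which trivialize them. The category presented by these relations is a $K(\Pi,1)$, where $\Pi$ is the universal central extension of the infinite alternating group. By the Barratt--Priddy--Quillen theorem, $B\Pi^+$ carries the stable stems of degree at least $3$, so these must act trivially on $x$. The argument below uses a Postnikov truncation in place of this last identification.

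\subsection{Zones}

\block\label{Zones} Fix objects $o\in X$, $a\in X(o,o)$, $b\in X(a,a)$ and $e\in X(b,b)$, with $e$ representing the unit of the group $\pi_0X(b,b)$. They have dimensions $0,1,2,3$.

A \emph{zone} is a positive integer. For a finite set $U$ of zones, with largest element $N$, let $b_U$ be the $\#_0$-composite of $N$ terms, the $i$-th being $b$ if $i\in U$ and $a$ otherwise. We put $b_\emptyset=o$. For $\nu\in\N^U$, let $e^\nu$ be the $3$-arrow obtained by replacing the $b$ in zone $i$ by the $\#_2$-composite of $\nu_i$ copies of $e$. We think of it as having $\nu_i$ strands in zone $i$.

Let $\Ncal_U$ be the strict monoidal category, enriched in $\infty$-categories, with objects $\N^U$ and homs $\Hom_3(e^\nu,e^{\nu'})$. The arrows of these homs are called its \emph{cells}, and objects are identified with identity cells. We write
\[z\otimes z'=z\,\#_2\,z',\qquad z;z'=z\,\#_3\,z',\qquad z*z'=z\,\#_4\,z'.\]

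For $U\subset U'$ there is a strict monoidal functor $\Ncal_U\to\Ncal_{U'}$,
\[z\mapsto z\,\#_1\,b_{U'\setminus U}.\]
Here and below, terms are padded on the right by $\#_0$-composition with copies of $a$ until they have the same length. These functors compose strictly, and extend objects by zero. We omit them from the notation, and say that a cell coming from $\Ncal_U$ is \emph{supported} on $U$. We write $e_i$ for the object with one strand, in zone $i$, and $e_U=\bigotimes_{i\in U}e_i$.

\block\label{LemCommute}
\Lem{Let $z,z'$ be cells supported on $U,U'$. Suppose that the source and target of $z$ have no strand in $U'$, and those of $z'$ have no strand in $U$. Then $z\otimes z'=z'\otimes z$.}

\Dem{Let $j\notin U$. Enlarging $U$, we may suppose that we compute in $\Ncal_{U\cup\{j\}}$. There $z$ is $z\,\#_1\,b_{\{j\}}$ and $e_j$ is $b_U\,\#_1\,e_{\{j\}}$. By the exchange law, both $z\otimes e_j$ and $e_j\otimes z$ are equal to $z\,\#_1\,e_{\{j\}}$. Now if $z:v\to w$ and $z':v'\to w'$ are as in the statement,
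\[z\otimes z'=(z\otimes v');(w\otimes z')=(v'\otimes z);(z'\otimes w)=z'\otimes z.\]}

\block\label{NetA} By the lemma, the spaces $A_U=|X(e_U,e_U)|$, for $U\neq\emptyset$, form a net under $\otimes$. Multiplication by a vertex is a whiskering, so this net is invertible. We choose base points and put
\[E=K(A).\]

\subsection{Delooping}

\block\label{PropDeloop} By \ref{PropLoops} and \ref{LemNet} we have $\Omega^\infty E\simeq\Omega^4|X|$. We need this equivalence to deloop four times.

\Prop{The $3$-connected cover of $|X|$ is equivalent to $\Omega^\infty\Sigma^4E$.}

The rest of this subsection is the proof. We let $\Omega^\infty\Sigma^3E$ act on $\Omega|X|$ from the right, in a way that commutes with left translations.

\block\label{ZoneZero} Add a zone $0$ on the left, in which arbitrary arrows are allowed. For $1$-arrows $f,f':o\to o$, let $\Ncal_U(f,f')$ be the following $\infty$-category. Its objects are the $2$-arrows $\gamma:f\to f'$. Its $1$-arrows are the pairs $(w,\nu)$, with $w$ a $3$-arrow between such objects and $\nu\in\N^U$. Its cells from $(w,\nu)$ to $(w',\nu')$ form $\Hom_3(w\#_0e^\nu,w'\#_0e^{\nu'})$. The compositions are again $\otimes$, $;$ and so on, and $\Ncal_U(o,o)=\Ncal_U$.

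Supports are enlarged by $z\mapsto z\#_1(f'\#_0b_{U'\setminus U})$. A $2$-arrow $\gamma$ in zone $0$ acts on either side, by $\gamma z=\gamma\#_1z$ and $z\gamma=z\#_1\gamma$. These three kinds of operations are strict functors, and they commute with one another.

Let $z$ be a cell of $\Ncal_U(f,f')$ from the object $\gamma_-$ to the object $\gamma_+$, and $z'$ a cell of $\Ncal_{U'}(f',f'')$ from $\gamma'_-$ to $\gamma'_+$, with $U\cap U'=\emptyset$. We claim that
\begin{equation}\label{eqExchange}
(z\gamma'_-)\otimes(\gamma_+z')=(\gamma_-z')\otimes(z\gamma'_+).
\end{equation}
If $z'$ is a $1$-arrow, both sides are $z\#_1z'$ by the exchange law. If $z$ is a $1$-arrow $(w,\nu)$, both sides are $w\,\#_1\,z'\,\#_1\,(f''\#_0e^\nu)$. The general case follows as in \ref{LemCommute}, since both sides are functorial for the composition $;$.

Write $z\odot z'$ for the common value of (\ref{eqExchange}). This is the usual way of obtaining a horizontal composition from whiskerings satisfying an exchange relation. So $\odot$ is associative and satisfies the exchange law with the other compositions, as long as the supports involved are pairwise disjoint. It also satisfies the exchange law with $\#_0$-composition on the left by arrows of $\Hom_0(o,o)$, as one sees on the formula.

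Finally, a cell $\lambda$ of $\Ncal_{U'}$ acts on $z$ by
\[z\cdot\lambda=z\otimes(\gamma_+\#_0\lambda)=(\gamma_-\#_0\lambda)\otimes z=z\odot(f'\#_0\lambda)=(f\#_0\lambda)\odot z.\]
These equalities follow from (\ref{eqExchange}). They say that the action is central for $\otimes$ and $\odot$.

\block Put $Y=X(o,o)$. The space $|Y|$ is the realization of a three-fold simplicial space, given by the compositions $\#_1,\#_2,\#_3$. In degree $(n_1,n_2,n_3)$ this is a sum, over composable arrays of $3$-arrows, of products $\prod_j|\Hom_3(w_j,w'_j)|$ with $n_1n_2n_3$ factors. Define $\widetilde Y$ by replacing each such product with
\[\hocolim_{(U_j)\text{ disjoint}}\ \prod_j|M_{U_j}(w_j,w'_j)|,\]
where $M_\emptyset(w,w')=\Hom_3(w,w')$ and $M_U(w,w')=X(w\#_0e_U,w'\#_0e_U)$ for $U\neq\emptyset$. The transition maps are the actions of the base points of $A$. The inner faces are given by $\odot$, by $\otimes$, and by $(z,z')\mapsto(z\cdot e_{U'});(z'\cdot e_U)$. By \ref{ZoneZero}, this is a three-fold simplicial space.

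The inclusion $|Y|\to|\widetilde Y|$ is a weak equivalence. Indeed, by the proof of \ref{LemNet}, $\widetilde Y$ satisfies the Segal conditions, and its space $M(w,w')$ of cells from $w$ to $w'$ is equivalent to $|X(w,w')|$ when $w,w'$ have dimension $3$. We now realize one direction at a time, using \ref{LemIdeal}.
\begin{itemize}
\item Between $\gamma,\gamma'$ of dimension $2$ we have a Segal groupoid, each object of which is equivalent to one of dimension $3$. Its realization is equivalent to $|X(\gamma,\gamma')|$.
\item Between $f,f'$ of dimension $1$ we obtain a space equivalent to $|X(f,f')|$, with one extra component when $f=f'$.
\item The complements of these extra components satisfy the hypotheses of \ref{LemIdeal}, which gives the claim.
\end{itemize}

The same construction, applied to arrays in which every $3$-arrow is $o$, gives the value of the $\Gamma$-space $A^h$ on $S^1\wedge S^1\wedge S^1$. This is $\Omega^\infty\Sigma^3E$. Consider one array of $\widetilde Y$ together with $r$ arrays of this second kind, all the supports being disjoint. Since the action $z\cdot\lambda$ is central, we obtain a simplicial object in $r$. It is an action on $|\widetilde Y|$, in Segal's sense, of the group $\Omega^\infty\Sigma^3E$, whose delooping is $\Omega^\infty\Sigma^4E$.

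The monoid $G=|\Hom_0(o,o)|$ acts on all this from the left by $\#_0$. By \ref{LemIdeal}, $BG\simeq|X|$ and $|Y|$ is the $G$-space $\Omega BG$. The group of $G$-equivariant self-equivalences of $|\widetilde Y|$ therefore has delooping $|X|$, and the right action gives a map $\Omega^\infty\Sigma^4E\to|X|$. On loop spaces it is an orbit map of the action. On four-fold loop spaces it is thus the map $\lambda\mapsto z\cdot\lambda$ from $A^h(1)$ to $M(w,w)$, for a fixed $z$, which is an equivalence. This proves proposition \ref{PropDeloop}. $\square$

\subsection{Hurwitz words}

\block\label{Words} This subsection does not involve $X$. Let $\Lambda$ be a set of \emph{labels} and $D$ a set of \emph{places}. Let $\Alt(D)$ be the group of even permutations of $D$ with finite support.

A \emph{letter} is a pair $\la=(l,h)$, where $l$ is a label and $h=(h_1,h_2,h_3)$ is a triple of distinct places. Its permutation $g_\la$ is the $3$-cycle $h_i\mapsto h_{i+1}$, indices being taken modulo $3$. A \emph{word} is a sequence $m=\la_1\cdots\la_r$ of letters with distinct labels, and $g_m=g_{\la_1}\circ\dots\circ g_{\la_r}$. A permutation $g$ acts on the places of a word $n$, giving a word ${}^gn$. We write ${}^mn$ and $n^m$ for the actions of $g_m$ and $g_m^{-1}$. Words are taken modulo the \emph{Hurwitz relations}
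\[\lb\,\la=\la\,\lb^{\la}.\]
These preserve $g_m$, and they allow us to put the labels of a word in any order. For words with disjoint labels they imply
\[n\,m=m\,n^m,\qquad m\,n={}^mn\,m.\]

Let $\Hcal(\Lambda,D)$ be the category whose objects are the finite subsets of $\Lambda$, and whose morphisms $L\to L'$, for $L\subset L'$, are the words with set of labels $L'\setminus L$. Composition is concatenation.

\block\label{PropHurwitz}
\Prop{If $\Lambda$ and $D$ are infinite, then $|\Hcal(\Lambda,D)|$ is a $K(\Pi,1)$, and $m\mapsto g_m$ identifies $\Pi$ with the universal central extension $\widetilde\Alt(D)$ of $\Alt(D)$.}

\Dem{We use that an even permutation is a product of exactly $r$ three-cycles, for every large enough $r$. A label is called fresh if it lies outside the finite set of labels under discussion.

\emph{The category has a calculus of fractions.} We first show that two morphisms $m,m'$ with the same source have a common extension by words whose labels are fresh or occur in $m$ or $m'$. We may suppose that they have the same labels, in the same order, and we then use only fresh labels. If $\la,\la'$ are letters with the same label, choose a word $n$ on fresh labels with ${}^n\la=\la'$. Then $\la'\,n=n\,\la=\la\,n^\la$. In general write $m=\la m_1$ and $m'=\la'm'_1$. By induction we have $\la n=\la'n'$ and $m_1r=m'_1r'$, with $n$ and $r$ on disjoint sets of fresh labels. Then
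\[m\,n^{m_1}r=\la\,n\,m_1r=\la'n'm'_1r'=m'\,n'^{\,m'_1}r'.\]
Next, suppose that $rm=rm'$. Then $g_m=g_{m'}$, so $m\,r^m=m'\,r^m$ as words. Renaming the labels of $r^m$ by fresh ones gives a morphism $n$ with $mn=m'n$.

It follows \cite[section 7]{DK} that $\Hcal$ has the homotopy type of its groupoid of fractions, which is connected. For words $m,m'$ with the same labels, disjoint from $L$, let $[m,m']_L=m\,m'^{-1}$ be the corresponding automorphism of $L$. Every element of the group $\Pi$ of automorphisms of $\emptyset$ has this form. The homomorphism $[m,m']\mapsto g_mg_{m'}^{-1}$ from $\Pi$ to $\Alt(D)$ is onto. If $n:L\to L'$ has no label in common with $m$, the relations give
\begin{equation}\label{eqConj}
[m,m']_L\;n={}^gn\;[m,m']_{L'},\qquad\text{where }g=g_mg_{m'}^{-1}.
\end{equation}

\emph{The kernel is central.} By (\ref{eqConj}), it suffices to show that any element of $\Pi$ can be written without using a given finite set of labels. By induction it is enough to remove one label $l$. Write the element as $[m\la,m'\la']$, where $\la,\la'$ have label $l$. We can enlarge the set $L$ of labels of $m$ at will, by appending to both terms a word with trivial permutation and moving it past $\la$ and $\la'$. So we may suppose that there is $n:\emptyset\to L$ with ${}^n\la=\la'$. Then $n\,\la=\la'n={}^{\la'}n\;\la'$. Hence $[\la,\la']_L=n^{-1}\;{}^{\la'}n$, and our element $m\,[\la,\la']_L\,m'^{-1}$ comes from $\Hcal(\Lambda\setminus\{l\},D)$.

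\emph{The group $\Pi$ is perfect.} Let $\varphi$ be a functor from the groupoid of fractions to an abelian group, and let $\la,\la':L\to L'$ be letters. Choose a fraction $w=[m,m']$ on fresh labels whose permutation $g$ sends $\la$ to $\la'$. Applying (\ref{eqConj}) to a letter $L\to L'$ fixed by $g$ gives $\varphi(w_L)=\varphi(w_{L'})$. Applying it to $\la$ then gives $\varphi(\la)=\varphi(\la')$. So $\varphi$ vanishes on $\Pi$.

Finally, the kernel of $\widetilde\Alt(D)\to\Alt(D)$ has order $2$, by Schur's theorem. Each $3$-cycle therefore has a unique lift of order $3$. These lifts satisfy the Hurwitz relations, so they define a map $\Pi\to\widetilde\Alt(D)$ over $\Alt(D)$. A map from a perfect central extension to the universal one is an isomorphism.}

\block\label{NetsC} For $T\subset\N$ finite, let $D_T$ and $\Lambda_T$ be two copies of $T\times\{0,1\}$. The second coordinate is called the colour, and $\chi_0:D_T\to\{0,1\}$ is the projection.

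Let $\Ccal_T$ be the category whose objects are the pairs $(L,\chi)$, with $L\subset\Lambda_T$ and $\chi:D_T\to\{0,1\}$. Its morphisms are given by the words $m:L\to L'$, each going from $(L,\chi)$ to $(L',\chi\circ g_m)$. Let
\[\Ccal'_T=\Hcal(T\times\{0\},T\times\{0\})\times\Hcal(T\times\{1\},T\times\{1\}).\]
It maps to $\Ccal_T$ by concatenation, with $\chi=\chi_0$. Letters on disjoint places commute, so the nerves of these categories form nets $\Ccal'\to\Ccal$ on $\N$, with base points $(\emptyset,\chi_0)$.

\Prop{The cofibre $W$ of $K(\Ccal')\to K(\Ccal)$ is connective and $2$-truncated.}

\Dem{Let $T$ be infinite. Then $\Ccal_T$ is the covering of $\Hcal(\Lambda_T,D_T)$ given by the action of $\Alt(D_T)$ on the functions $\chi$ which agree with $\chi_0$ almost everywhere. The orbits are indexed by $\sum(\chi-\chi_0)\in\Z$. By \ref{PropHurwitz}, each component is $B\Gamma$, where $\Gamma$ is the stabilizer of some $\chi$ in $\widetilde\Alt(D_T)$. Also $|\Ccal'_T|\simeq B(\widetilde\Alt\times\widetilde\Alt)$.

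The commutator subgroup $\Gamma'$ of $\Gamma$ is perfect and has index $2$. It is the image of the product of the groups $\widetilde\Alt$ of the two fibres of $\chi$, and the kernel of this map is central.

Let $T\subset T'$ be infinite. A bijection $D_T\to D_{T'}$ compatible with $\chi$ gives an isomorphism of stabilizers. On any finitely generated subgroup, the map induced by the inclusion is conjugate to this isomorphism by an element of the commutator subgroup. So the inclusion is an isomorphism on the homology of $\Gamma$ and of $\Gamma'$, and hence an equivalence on plus constructions. The same holds for $\Ccal'$.

Lemma \ref{LemNet} now identifies $\Omega^\infty K(\Ccal')\to\Omega^\infty K(\Ccal)$, on the components of the base point, with
\[B(\widetilde\Alt\times\widetilde\Alt)^+\to B\Gamma'^+\to B\Gamma^+.\]
The second map is a covering. The plus construction preserves the fibre sequence of a central extension of perfect groups \cite{Berrick}, so the first map has a $1$-truncated fibre. The composite is therefore injective on $\pi_2$ and bijective on $\pi_j$ for $j\geqslant3$.}

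\subsection{Cutting and splicing strands}

\block\label{Private} Enumerate the zones by $\N\times(\{0\}\sqcup J)$, where $J$ contains two indices for each place in $D_\N$ and twelve for each label in $\Lambda_\N$. The first coordinate is the \emph{row}. The zones $(i,0)$ are \emph{main}, and the others are \emph{private}.

Fix a finite non-empty set $S$ of rows. In this subsection $e$ denotes the object $e_{S\times\{0\}}$, and $1$ is the unit object. Let $v,w$ be tensor powers of $e$, and let $F\subset J$ be finite. A \emph{cell $v\to w$ using $F$} is a cell
\[v\otimes e_{S\times F}\to w\otimes e_{S\times F}\]
supported on $S\times(\{0\}\cup F)$. It can be regarded as using any larger set, by tensoring it with more private strands. We compose such cells with $;$ after enlarging their sets to a common one, and we tensor them when they use disjoint sets. By \ref{LemCommute}, private strands commute with all cells that do not use them. We can therefore suppress them, and compute with the following rules.
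\begin{itemize}
\item The axioms of a strict monoidal category enriched in $\infty$-categories hold, provided that the factors of each tensor product use disjoint sets.
\item In particular the Eckmann--Hilton argument applies. Call the cells $1\to1$ \emph{scalars}. A scalar commutes with any cell $1\to w$ or $v\to1$ using a disjoint set.
\item A \emph{private scalar}, meaning one supported on private zones only, commutes with every cell using a disjoint set.
\end{itemize}
Products with scalars are written by juxtaposition. Note that a cell $x:e\to e$ supported on main zones uses the empty set, so it can be tensored with itself.

\block\label{Choices} We now choose some cells. Each is chosen for a single row, and is defined for a general $S$ as the tensor product over the rows of $S$.

For each place $\delta$, choose $4$-arrows
\[Y_\delta:1\to e,\qquad\bar Y_\delta:e\to1,\]
each using one of the two indices of $\delta$. For each label $l$ and each $i\in\Z/3$, choose $4$-arrows
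\[t_i,\ \bar y_i:e\to1,\qquad y_i,\ \bar t_i:1\to e,\]
each using one of the twelve indices of $l$. All these exist because the $3$-arrow $e$ of \ref{Zones} represents the unit of $\pi_0X(b,b)$.

Solving division problems, choose also $5$-arrows, the \emph{cuts} and the \emph{splices}:
\begin{align*}
\alpha_i&:c_i\,e\Rightarrow t_i;y_i,&\beta_i&:t_i;y_{i+1}\Rightarrow c'_i\,e,\\
\bar\alpha_i&:\bar c_i\,e\Rightarrow\bar y_i;\bar t_i,&\bar\beta_i&:\bar y_{i+1};\bar t_i\Rightarrow\bar c'_i\,e.
\end{align*}
The unknowns $c_i,\bar c_i,c'_i,\bar c'_i$ are private scalars of dimension $4$, each using the two indices that occur on the other side of its arrow. Put $c_l=\prod c_i\bar c_i$ and $c'_l=\prod c'_i\bar c'_i$.

Let $x_1,x_2,x_3:e\to e$ be $4$-arrows using the empty set. The scalars $y_i;x_i;\bar y_i$ commute, so the following composite is defined:
\[p_l(x_1,x_2,x_3)=\Big(\bigotimes_{i=1}^3\alpha_i;x_i;\bar\alpha_i\Big)*\Big(\bigotimes_{i=1}^3\beta_i;x_{i+1};\bar\beta_i\Big).\]
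It goes from $c_l\,x_1\otimes x_2\otimes x_3$ to $c'_l\,x_2\otimes x_3\otimes x_1$. It cuts each strand on both sides of $x_i$, permutes the three loose segments, and splices them back.

\block\label{LemTransport} Fix a finite set $D$ of places. For a tuple $\bd=(d_1,\dots,d_r)$ of distinct places and a cell $z:e^{\otimes r}\to e^{\otimes r}$ using no index of a place, define the scalar
\[\cl{z}_\bd=(Y_{d_1}\otimes\dots\otimes Y_{d_r});z;(\bar Y_{d_1}\otimes\dots\otimes\bar Y_{d_r}).\]
A \emph{filling} is a function $\xi$ from $D$ to the $4$-arrows $e\to e$ using the empty set. Put $H(\xi)=\prod_\delta\cl{\xi(\delta)}_\delta$. Since scalars commute, this equals $\cl{\bigotimes_j\xi(d_j)}_\bd$ for \emph{every} ordering $\bd$ of $D$. For a letter $\la=(l,h)$, put
\[\la(\xi)=\cl{p_l(\xi(h_1),\xi(h_2),\xi(h_3))}_h\prod_{\delta\notin h}\cl{\xi(\delta)}_\delta\ :\ c_l\,H(\xi)\Rightarrow c'_l\,H(\xi\circ g_\la).\]

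\Lem{Let $\bd=(d_1,\dots,d_r)$ be an ordering of $D$, and $\la=(l,h)$ a letter. Let $z:e^{\otimes r}\to e^{\otimes r}$ be a cell of any dimension, using no index of $l$ or of a place. Suppose that its $4$-source is $c\bigotimes_j\xi(d_j)$ and its $4$-target is $c'\bigotimes_j\xi'(d_j)$, where $c,c'$ are private scalars. Then
\[\big(c_l\,\cl{z}_\bd\big)*\big(c'\,\la(\xi')\big)=\big(c\,\la(\xi)\big)*\big(c'_l\,\cl{z}_{g_\la^{-1}\bd}\big).\]}

\Dem{The idea is that $\la$ can be seen as acting on the caps only. Write $g=g_\la$ and let $\sigma_i$ be the scalar $Y_{h_i};t_i$. Put
\[P_{h_i}=Y_{h_i};\alpha_i:c_iY_{h_i}\Rightarrow\sigma_i\,y_i,\qquad Q_{h_i}=Y_{h_i};\beta_i:\sigma_i\,y_{i+1}\Rightarrow c'_iY_{h_i},\]
and $P_\delta=Q_\delta=Y_\delta$ for $\delta\notin h$.

If $d_j=h_i$, the target of $P_{d_j}$ is $\sigma_iy_i$ and the source of $Q_{g^{-1}d_j}$ is $\sigma_{i-1}y_i$. Scalars commute with cells out of $1$, so the target of $\bigotimes_jP_{d_j}$ equals the source of $\bigotimes_jQ_{g^{-1}d_j}$. Let $\theta:1\to e^{\otimes r}$ be their $*$-composite. Up to private scalars, it goes from $\bigotimes Y_{d_j}$ to $\bigotimes Y_{g^{-1}d_j}$. Define $\bar P$, $\bar Q$ and $\bar\theta:e^{\otimes r}\to1$ in the same way with the barred cells.

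For any filling $\xi$, the exchange law gives
\[\theta;\bigotimes_j\xi(d_j);\bar\theta=\Big(\prod_\delta P_\delta;\xi(\delta);\bar P_\delta\Big)*\Big(\prod_\delta Q_{g^{-1}\delta};\xi(\delta);\bar Q_{g^{-1}\delta}\Big).\]
The right side does not depend on $\bd$, and expanding the definition of $p_l$ shows that it is $\la(\xi)$. By the exchange law between $;$ and $*$, both sides of the equation of the lemma are then equal to $\theta;z;\bar\theta$.}

\block\label{NetZ} Choose a frame $X_\bullet$. Everything above makes sense in each $X_q$, with the cells of \ref{Choices} kept constant. Let $Z_S$ be the simplicial set whose $q$-simplices are the following data in $X_q$:
\begin{itemize}
\item an arrow $x:e\to e$ of dimension $4$, using the empty set;
\item for each label $l$, a private scalar $\kappa_l:c_l\Rightarrow c'_l$ of dimension $5$, and an arrow of dimension $6$
\[u_l:\ \kappa_l\;x\otimes x\otimes x\ \Rrightarrow\ p_l(x,x,x),\]
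both using the indices of $l$.
\end{itemize}
Cells on disjoint sets of rows commute, so $Z$ is a net on the set of rows.

Each pair $(\kappa_l,u_l)$ is a solution of a division problem determined by $x$. Since $X_q\to X^{\partial\Delta^q}$ is a fibration, $Z_S\to O(e,e)$ is a trivial Kan fibration. By \ref{Frames}, the net $Z$ is therefore equivalent to the restriction of $A$ to the main zones. By \ref{LemNet},
\[K(Z)\simeq E.\]
We fix base points of $Z$. Their product is a vertex $(x^0,\kappa^0,u^0)$ of each $Z_S$.

The scalars also form a net $B$, on $\N\times(D_\N\sqcup\Lambda_\N)$. A finite subset $U$ of this set determines a set of private zones and a set of rows. Let $B_U=|X_\bullet(f,f)|$, where $f$ has one strand in each of these private zones, and is taken with support enlarged by the main zones of these rows. By \ref{LemCommute}, $B$ is a net, and it is invertible.

\block\label{PropPairing}
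\Prop{There is a pairing $\Phi:|\Ccal_T|\times Z_S\to B_{S\times(D_T\sqcup\Lambda_T)}$ such that:
\begin{enumerate}
\item The induced map $K(\Ccal')\otimes K(Z)\to K(B)$ is null.
\item For some $\omega\in\pi_0K(\Ccal)$, the map $\Phi(\omega,-):K(Z)\to K(B)$ is an equivalence.
\end{enumerate}}

\Dem{Let $(x^1,\kappa^1,u^1)$ be a simplex of $Z_S$. To $\chi:D_T\to\{0,1\}$ attach the filling $\xi_\chi(\delta)=x^{\chi(\delta)}$. Define $\Phi$ on objects by
\[\Phi(L,\chi)=H(\xi_\chi)\prod_{l\in L}c'_l\prod_{l\in\Lambda_T\setminus L}c_l.\]
Send a letter $\la$ out of $(L,\chi)$ to $\la(\xi_\chi)$, multiplied by the scalars $c_l$ or $c'_l$ of the other labels.

Let $\lb=(l',h')$ be a letter with another label. Apply lemma \ref{LemTransport} to an ordering $\bd$ beginning with $h'$ and to
\[z=p_{l'}(\xi(d_1),\xi(d_2),\xi(d_3))\otimes\xi(d_4)\otimes\dots\otimes\xi(d_r),\qquad\xi=\xi_\chi.\]
It gives $\Phi(\lb)*\Phi(\la)=\Phi(\la)*\Phi(\lb^\la)$, which is the Hurwitz relation. So $\Phi$ is a functor on $\Ccal_T$. It is natural in the simplicial degree. It is multiplicative in $T$ because scalars commute, and in $S$ because all the cells involved are tensor products over disjoint sets of rows. It is thus a pairing.

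\emph{1.} On $\Ccal'_T$, let $\Psi$ be the functor which agrees with $\Phi$ on objects, and sends a letter of label $l$ and colour $\epsilon$ to $\kappa^\epsilon_l$, multiplied by the remaining factors of its source. It is again a pairing. It factors through the net of the posets of subsets of $\Lambda_T$. These are contractible, so $\Psi$ induces the zero map on $K(\Ccal')\otimes K(Z)$.

For such a letter $\la=(l,h)$, the three places of $h$ are filled with $x^\epsilon$. So $\cl{u^\epsilon_l}_h$, multiplied by the remaining factors, is a $6$-arrow $\Upsilon(\la):\Psi(\la)\Rrightarrow\Phi(\la)$. We claim that $\Upsilon$ also satisfies the Hurwitz relations. Since $\kappa_{l'}$ is a private scalar,
\[\Psi(\lb)*\Upsilon(\la)=\Upsilon(\la)*\Psi(\lb^\la).\]
Lemma \ref{LemTransport}, with $u_{l'}$ in place of $p_{l'}$ in the cell $z$ above, gives
\[\Upsilon(\lb)*\Phi(\la)=\Phi(\la)*\Upsilon(\lb^\la).\]
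Composing these two equations along $\#_5$ and using the exchange law, we obtain
\[\Upsilon(\lb)*\Upsilon(\la)=\Upsilon(\la)*\Upsilon(\lb^\la).\]
So $\Upsilon(m):\Psi(m)\Rrightarrow\Phi(m)$ is well defined for each morphism $m$ of $\Ccal'_T$. It is strictly compatible with composition, and multiplicative in $S$ and $T$. Regarding $\Upsilon(m)$ as an edge in a hom-space, we obtain in each degree of the bar construction a homotopy from $\Psi$ to $\Phi$. These assemble into a homotopy of pairings, which proves the first point.

\emph{2.} Let $T$ have one element, and let $\delta$ be its place of colour $0$. Let $\chi_1$ be the constant function $1$ on $D_T$. The difference $\omega=(\emptyset,\chi_1)-(\emptyset,\chi_0)$ is an element of $\pi_0K(\Ccal)$. The maps of nets $\Phi(\emptyset,\chi_1)$ and $\Phi(\emptyset,\chi_0)$ are products of maps with disjoint supports, and differ only in the factor at $\delta$. By \ref{Sums}, $\Phi(\omega,-)$ is the difference of the maps induced by $\cl{x^1}_\delta$ and by $\cl{x^0}_\delta$.

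The second factors through the terminal net, so it is zero on $K(Z)$. The first is the equivalence $Z_S\to|X_\bullet(e,e)|$ followed by a whiskering. It induces an equivalence of spectra by \ref{LemNet}.}

\block\label{ThObstruction}
\Th{The $3$-connected cover of the homotopy type of a Simpson groupoid is the infinite loop space of a spectrum which is a retract of an $R$-module.}

\Dem{By the first point of \ref{PropPairing}, the map $K(\Ccal)\otimes K(Z)\to K(B)$ extends to $W\otimes K(Z)$. By the second, the composite
\[K(Z)\xrightarrow{\ \omega\ }W\otimes K(Z)\longrightarrow K(B)\]
is an equivalence. So $E$ is a retract of $W\otimes E$. The functor $\tau_{\leqslant2}$ is lax monoidal on connective spectra, and $W=\tau_{\leqslant2}W$ by \ref{NetsC}. Hence $W$ is an $R$-module, and so is $\Sigma^4W\otimes E$. We conclude by \ref{PropDeloop}.}

\section{Construction of the models}\label{SecModels}

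We now show that there is no further obstruction. The main theorem of \cite{H1} attaches to each arrow of a positive polygraph a rigid diagram, its polyplex. The top cells of this diagram form a finite set, and the cells of the two top dimensions form a graph. This is the information needed to glue manifolds of dimension $0$ and $1$, and surfaces up to bordism. Spin bordism agrees with framed bordism in these dimensions, and we obtain a model of the $(n+2)$-type of $S^n$. As $n$ varies, these models form a spectrum object of $\Gcal$, from which all $R$-modules are obtained by colimits.

\subsection{Polygraphs labelled by spin manifolds}

\block Let $\Omega_j$ denote the spin bordism groups. We have $\Omega_0=\Z$ and $\Omega_1=\Omega_2=\Z/2$. The last two are generated by $C$ and $C\times C$, where $C$ is the spin circle obtained by gluing the ends of $[0,1]$ by the identity. Fix $n\geqslant4$.

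\Def{A \emph{labelling of degree $n$} of an $\infty$-category consists of:
\begin{itemize}
\item for each $n$-arrow $w$, a compact spin $0$-manifold $V_0(w)$;
\item for each $(n+1)$-arrow $w$, a spin cobordism $V_1(w)$ from $V_0(\pi_n^-w)$ to $V_0(\pi_n^+w)$;
\item for each $(n+2)$-arrow $w$, a bordism class, relative to the boundary, $V_2(w)$ of spin cobordisms with corners from $V_1(\pi_{n+1}^-w)$ to $V_1(\pi_{n+1}^+w)$;
\item isomorphisms, up to isotopy, which identify the values of $V_0$ and $V_1$ on a composite with the corresponding disjoint union or gluing, and their values on an identity with the empty set or a cylinder.
\end{itemize}
These isomorphisms must be compatible with boundaries and with the unit, associativity and exchange laws. Under them, $V_2$ must send composites to disjoint unions or gluings and identities to cylinders, and must agree on the source and target of each $(n+3)$-arrow.}

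Labellings pull back along all functors, whether or not they preserve dimension.

\block\label{LemLabel}
\Lem{Let $P$ be a positive polygraph, with a labelling of the free $\infty$-category on its $(k-1)$-skeleton. Suppose given labels with the correct boundaries for its $k$-cells if $n\leqslant k\leqslant n+2$. If $k=n+3$, suppose that $V_2$ agrees on the source and target of each $k$-cell. Then the labelling extends to the $k$-skeleton, uniquely up to isomorphism.}

\Dem{Each arrow $w$ is represented by a unique map from a polyplex, and the polyplex of a composite is the pushout of those of its factors \cite[2.4.1 and 2.4.9]{H1}.

For $k=n$, let $V_0(w)$ be the disjoint union of the labels of the $n$-cells of the polyplex of $w$.

For $k=n+1$, each $n$-cell of the polyplex occurs either in its source or in the target of a unique $(n+1)$-cell, exactly once, and dually \cite[2.4.4 and 2.4.5]{H1}. Take the labels of the $(n+1)$-cells, and a cylinder on the label of each $n$-cell, and glue the ends of each cylinder as these incidences prescribe. This defines $V_1(w)$.

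In both cases the pushouts provide the required isomorphisms. They are compatible with the axioms because the maps of polyplexes inducing them are unique. Given any other extension, an expression of $w$ in terms of generators yields an isomorphism with this one. It does not depend on the expression, since two expressions are related by the axioms.

For $k=n+2$, the pairs of parallel $(n+1)$-arrows equipped with a bordism class are the $(n+2)$-arrows of a strict $(n+2)$-category, because the axioms hold for surfaces up to diffeomorphism. We use the universal property of the free $\infty$-category. There is nothing to choose for the other values of $k$.}

\block\label{PropSphere} Define a labelled positive polygraph $P_n$ by induction on the dimension. It has one cell for each pair of parallel non-identity arrows and each admissible label between them, labels being taken in a set of representatives of the isomorphism classes. In dimension $n+3$ this means one cell when the two values of $V_2$ agree. In dimensions below $n$ and above $n+3$ it means exactly one cell, and there is a single $0$-cell.

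The cells which, together with all cells of their boundary, have empty labels form a copy $P^\emptyset\subset P_n$ of the terminal positive polygraph. We use the same letter for a polygraph and its free $\infty$-category.

\Prop{$P_n$ is a Simpson groupoid, and $|P_n|\simeq\tau_{\leqslant n+2}S^n$.}

\Dem{Two parallel arrows $s,t$ of dimension $n+j$, with $0\leqslant j\leqslant2$, have a difference $d(s,t)\in\Omega_j$. In the other dimensions put $d=0$. By construction $P_n(s,t)$ is non-empty exactly when $d(s,t)=0$. In that case its objects realize all possible differences with any given one. Whiskerings preserve $d$, so every division problem has a solution. By \ref{PropLoops}, $\pi_{n+j}|P_n|=\Omega_j$ for $0\leqslant j\leqslant2$, and the other homotopy groups vanish.

It remains to show that composition with $\eta$ sends the class of $M$ to the class of $M\times C$, for $M$ a point or $C$. Pass to an iterated hom of $P_n$, based in $P^\emptyset$, so that $M$ represents an element of $\pi_4$. By \ref{PropDeloop}, we can compute the action of $\eta$ in the net $A$ of this Simpson groupoid, with $a,b,e$ and the base points chosen in $P^\emptyset$.

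Let $x_i\in A_{\{i\}}$, for $i=1,2,3$, be labelled by $M$. Let $f_{ij}$ be an edge of $A_{\{i,j\}}$ from $x_i$ to $x_j$ labelled by the cylinder on $M$, where base points are understood in the unoccupied zones. Consider the two loops
\[x_1\xrightarrow{f_{13}}x_3\xrightarrow{f_{32}}x_2\xrightarrow{f_{21}}x_1,\qquad x_1x_2\xrightarrow{f_{13}}x_3x_2\xrightarrow{f_{21}}x_3x_1\xrightarrow{f_{32}}x_2x_1.\]
The second moves two summands along the first until they are exchanged. In $\pi_1E$, its class is therefore that of the first plus $\eta\cdot[M]$.

The first loop is labelled by a cylinder, so its class is zero. The second is labelled by the transposition of $M\sqcup M$. Its class is the difference between the mapping tori of this transposition and of the identity, which are one and two copies of $M\times C$. So $\eta\cdot[M]=[M\times C]$. A generator $S^n\to|P_n|$ is thus an isomorphism on homotopy groups up to degree $n+2$.}

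\subsection{Modules over the truncated sphere}

\block\label{LemSpectrum} The Simpson groupoid $P^\emptyset$ is contractible, so it is a terminal object of $\Gcal$, and $P_n$ is a pointed object.

\Lem{There are pointed equivalences $P_n\simeq\Omega P_{n+1}$ in $\Gcal$.}

\Dem{Collapsing the two ends of the Gray cylinder $P_n\otimes D_1$, with the appropriate order of the factors, gives the $\infty$-category with two objects and $P_n$ as its only non-trivial hom \cite[appendix B]{AM}. The labelling of $P_n$ is a labelling of degree $n+1$ of this $\infty$-category. Pull it back to the cylinder.

By lemma \ref{LemLabel} and induction on skeleta, this labelling is isomorphic to the one induced by a morphism of polygraphs $P_n\otimes D_1\to P_{n+1}$. This morphism sends both ends, as well as $P^\emptyset\otimes D_1$, into $P^\emptyset$. It therefore defines a pointed map $\Sigma P_n\to P_{n+1}$ in $\Gcal$.

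An $n$-cell $y$ labelled by a point represents a generator of $\pi_n$. The cell $y\otimes D_1$ represents its suspension, and is again labelled by a point. So the adjoint map $P_n\to\Omega P_{n+1}$ is bijective on $\pi_n$. By \ref{PropSphere} the other homotopy groups are generated from $\pi_n$ by $\eta$ and $\eta^2$, so it is an equivalence.}

\block\label{ThModels}
\Th{For every $R$-module $M$, the space $\Omega^\infty M$ is the homotopy type of a Simpson groupoid.}

\Dem{The functor $\Map_\Gcal(D_0,-)$ is conservative and preserves limits. It preserves filtered colimits, because the generating cofibrations and the horn inclusions are maps between finitely presentable objects. So $D_0$ is a compact generator of $\Gcal$, and the induced functor $U:\Sp(\Gcal)\to\Sp$ on spectrum objects preserves all colimits \cite[1.4.3]{Lurie}.

By \ref{LemSpectrum}, the $P_n$ form an object $P$ of $\Sp(\Gcal)$. By \ref{PropSphere}, $UP\simeq R$.

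The polygraph $P_n$ is obtained from $P^\emptyset$ by attaching cells of dimension at least $n$, and $|P_n|$ is $(n+2)$-truncated. Its space of pointed endomorphisms is thus the limit of a tower with $2$-truncated fibres, so it is $2$-truncated. Taking the limit over $n$, we see that $\Map(P,P)$ is $2$-truncated.

The connective cover of the endomorphism ring of $P$ is therefore an $R$-algebra. Hence $R$ acts on $P$, and there is a colimit preserving functor $M\mapsto M\otimes_RP$ from $R$-modules to $\Sp(\Gcal)$. The $R$-linear map $R\to UP$ given by a generator of $\pi_0$ is an equivalence. So $U(M\otimes_RP)\simeq M$, and the zeroth term of $M\otimes_RP$ has homotopy type $\Omega^\infty M$.}

\subsection{Consequences and final remarks}

\block\label{CorFinal}
\Cor{\begin{enumerate}
\item A $3$-connected space is a retract of a modelled space if and only if it is a retract of $\Omega^\infty M$ for an $R$-module $M$.
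\item A $3$-connected space whose homotopy groups are $\Z[1/2]$-modules is modelled if and only if it is a product of Eilenberg--MacLane spaces.
\item A map from a $3$-connected complex of dimension $d$ to a modelled space is zero on $\pi_j$ for all $j\geqslant d+3$.
\item For $n\geqslant4$, the $m$-type of $S^n$ is modelled if and only if $m\leqslant n+2$.
\item The general Simpson conjecture is false, and there is no geometric realization functor as in \cite[A.9]{H1}.
\end{enumerate}}

\Dem{\begin{enumerate}
\item A $3$-connected retract of a space is a retract of its $3$-connected cover. Apply \ref{ThObstruction} and \ref{ThModels}.
\item We have $R[1/2]=H\Z[1/2]$, whose modules are products of Eilenberg--MacLane spectra. A simply connected retract of a product of Eilenberg--MacLane spaces is again such a product, since its Hurewicz maps are split injective. Conversely, $H\Z$-modules are $R$-modules.
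\item Let $Q$ be such a complex. By \ref{ThObstruction} it suffices to treat a map $Q\to\Omega^\infty M$. This factors through $\Omega^\infty(R\otimes Q)$, which is $(d+2)$-truncated.
\item For $m\leqslant n+2$, Freudenthal's theorem gives $\tau_{\leqslant m}S^n\simeq\Omega^\infty\Sigma^n\tau_{\leqslant m-n}\mathbb S$. For $m\geqslant n+3$, apply the previous point to $S^n\to\tau_{\leqslant m}S^n$, using $\pi_{n+3}S^n\neq0$.
\item The conjecture implies that every space is modelled. So does the existence of a functor as in \cite[A.9]{H1}. Indeed, such a functor is left Quillen and preserves the point, so its derived right adjoint sends any space to an object with that homotopy type.
\end{enumerate}}

\block Section \ref{SecObstruction} uses whiskerings and horizontal composites as strict operations, starting with the definition of $b_U$. These are the operations that are absent from regular $\infty$-categories, so the restriction made in \cite{H2} and \cite{CH} cannot simply be dropped. We make no claim about formulations of the conjecture in which whiskering is not a primitive operation, such as the fair categories of \cite{Kock}.

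\block We end with two questions.
\begin{itemize}
\item Is the functor $M\mapsto M\otimes_RP$ an equivalence between $R$-modules and $\Sp(\Gcal)$? The action of $W$ constructed in \ref{ThObstruction} is unital, but we have not shown it to be associative. This is the reason why retracts appear in the main theorem.
\item Does theorem \ref{ThObstruction} hold for the $2$-connected cover? Lemma \ref{LemCommute} has no analogue one dimension lower. Two $3$-arrows whose positions cross need not commute, as the example of S.~Forest recalled in \cite[2.5.3]{H1} shows.
\end{itemize}

\end{document}
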